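\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_\perp}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sP}{\mathsf P}
\newcommand{\sM}{\mathsf M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
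\DeclareMathOperator{\sgn}{sgn}

\title{Spontaneous symmetry breaking and non-uniqueness of invariant measures for the weakly damped stochastic KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the weakly damped Korteweg--de Vries (KdV) equation on the circle, driven only by an additive, white-in-time, spatially homogeneous noise. We show that it can have several invariant measures. Fix any $d\ge2$ and let the noise act, with a power law spectrum, on all wave numbers divisible by $d$. We prove that at large energy and small damping the invariant subspace of $2\pi/d$-periodic functions repels every sufficiently regular solution that starts outside it. Hence forcing all even modes does not give unique ergodicity, and the number of ergodic invariant measures can be arbitrarily large. The linearized KdV flow has no exponential instability, so the effect is induced by the noise. We identify its source in the exponentially narrow bands of the associated Hill operator, and we prove that such bands are present with high probability. The proof also constructs a distance to the invariant subspace whose logarithm grows on average even for perturbations of arbitrarily high frequency.
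\end{abstract}

{\small\noindent\textbf{Keywords:} stochastic PDEs, KdV equation, degenerate noise, non-uniqueness of invariant measures, noise-induced instability, averaging.}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the statistically steady states of
\begin{equation}\label{eq:main}
\dd u+(uu_x+u_{xxx}+\gamma u)\,\dd t
=A\sqrt\gamma\sum_{k\ge1}b_k\big(\cos(dkx)\,\dd W_k^c+\sin(dkx)\,\dd W_k^s\big),
\qquad x\in\R/2\pi\Z .
\end{equation}
Here $u$ has mean zero, $d\geq 2$ is an integer, and the $W_k^c,W_k^s$ are independent Brownian motions. The factor $\sqrt\gamma$ makes the mean energy of every steady state a fixed multiple of $A^2$, whatever the damping $\gamma>0$.

Glatt-Holtz, Martinez and Richards \cite{GMR} developed the ergodic theory of damped stochastic KdV with spatially regular noise. They proved that the invariant measure is unique in two situations: when the damping is large, and when all modes below a certain wave number are forced. They also conjectured that a few well chosen modes suffice \cite[Remark 6.2]{GMR}. These results leave open whether any hypothesis on a nonzero noise is needed at all. The noise in \eqref{eq:main} preserves the subspace of $2\pi/d$-periodic functions, but this does not decide the matter. If that subspace attracts, the invariant measure may well be unique, and for large damping it is.

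We prove that uniqueness fails. For every $d\ge2$, at large energy and small damping, the solutions of \eqref{eq:main} do not settle on the symmetry of the force.

\subsection{Literature Review}

Unique ergodicity for weakly damped dispersive equations was obtained by Debussche and Odasso \cite{DO} for the cubic Schr\"odinger equation, and in \cite{GMR} for KdV, with noise on sufficiently many modes. For parabolic problems, the theory of very degenerate noise goes back to Hairer and Mattingly \cite{HM}. It has recently been carried over to dispersive and hyperbolic problems. See \cite{CXZZ} for KdV with localized noise, \cite{CXZ} for the Schr\"odinger equation with bounded noise on two modes, and \cite{LL,LLS} for wave and Schr\"odinger equations with finite rank white noise. All of these are uniqueness theorems.

Non-uniqueness through the instability of an almost surely invariant subspace was proved by Coti Zelati and Hairer \cite{CH} for the Lorenz system, and by Bedrossian, Blumenthal and Punshon-Smith \cite{BBP} for Lorenz 96. Hairer and Stacy \cite{HS} obtained asymptotics of transverse exponents, and the resulting transitions, for these systems and for a two-dimensional Navier--Stokes model. These are the works closest to ours. The general scheme is that of stochastic persistence; see Bena\"im \cite{Be} and, in infinite dimensions, F\"oldes and Stacy \cite{FS}. In \cite{CH,BBP} the motion on the invariant subspace is an explicit Gaussian process. For \eqref{eq:main} it is a full stochastic KdV equation at large amplitude.

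In infinite dimensions one must also prevent the direction of a perturbation from escaping to high frequencies. For parabolic equations this has been done using the dissipation; see \cite{HR} and the subsequent works \cite{LLL,PR}. No such mechanism is available for \eqref{eq:main}. We know of no earlier proof of noise-induced non-uniqueness for a dispersive equation.

\subsection{Overview of Main Results}

We assume throughout that, for an integer $N\ge9$ and constants $c,C>0$,
\begin{equation}\label{eq:H}
N+\tfrac12<s<N+1,\qquad c\,k^{-s}\le b_k\le C\,k^{-s}\quad(k\ge1).
\end{equation}
Thus the noise lies in $H^N$, and $N$ may be as large as we wish. Let $P_t$ be the Markov semigroup of \eqref{eq:main} on the space $H^2$ of mean zero functions. Let $\cS_e\subset H^2$ be the subspace of $2\pi/e$-periodic functions. It is invariant whenever $e$ divides $d$.

\begin{Thm}[Spontaneous symmetry breaking]\label{thm:main}
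Let $d\ge2$ and assume \eqref{eq:H}. There is $A_0$, and for each $A\ge A_0$ there is $\gamma_0(A)>0$, such that the following holds for $0<\gamma\le\gamma_0(A)$. For every $u_0\in H^N\setminus\cS_d$, the measures
\[
\frac1T\int_0^TP_t(u_0,\cdot)\,\dd t,\qquad T\ge1,
\]
are tight on $H^2$, and each of their limit points $\nu$ as $T\to\infty$ is an invariant measure with $\nu(\cS_d)=0$.
\end{Thm}

\begin{Cor}[Non-uniqueness]\label{cor:main}
For the same parameters, \eqref{eq:main} has an ergodic invariant measure carried by $\cS_d$ and, for every prime $p$ dividing $d$, one carried by $\cS_{d/p}\setminus\cS_d$. These measures are mutually singular. In particular there are at least two ergodic invariant measures, and their number is unbounded as $d$ varies.
\end{Cor}

Keep the noise coefficient of such an equation fixed. Uniqueness is then restored by increasing the damping \cite[Theorem 1.6]{GMR}, or by adding arbitrarily weak noise on finitely many of the missing modes \cite[Theorem 1.5]{GMR}. So the additional hypothesis cannot be dropped from either theorem. In the conjecture of \cite{GMR}, the choice of the forced modes is essential, since even one half of all modes may not suffice.

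We do not determine the exact number of ergodic measures. The order of the parameters matters: $A$ is chosen first and $\gamma$ afterwards. The lower bound on $b_k$ is used for all $k$, so noise of finite rank is not covered.

\subsection{Proof Strategy and Principal Difficulties}

Write a solution as $q+w$, where $q\in\cS_d$ and $w$ is transverse to $\cS_d$. The free KdV flow, linearized at $q$, is diagonal in the basis of squared Bloch waves of $-\partial_x^2+q$, a structure classical since \cite{MT}. It merely rotates the coordinates $z_n$ of $w$. The noise does not act on $w$, but it moves $q$ and therefore the basis. This produces a random linear symplectic motion of $z$, on the same time scale $1/\gamma$ as the damping. Section \ref{sec:floquet} computes it.

After averaging over the rotations, this motion increases $\log\sum|z_n|^2$. The sign has the same origin as the positivity of exponents in the work of Furstenberg \cite{Fu} and Forni \cite{Fo}. The rate must beat the damping. The coupling of $z_n$ to other modes is inversely proportional to the group velocity of the $n$th Bloch wave, so narrow bands give very large rates. We have no formula for the law of $q$. Nevertheless, It\^o's formula for the free energy of the Hill operator shows that the lowest band is exponentially narrow with high probability (Section \ref{sec:avg}). The averaging is in the spirit of Kuksin and Piatnitski \cite{KPi}, but it must be uniform over all directions $w$.

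A perturbation at a very high frequency $m$ is simply damped, except for a weak leak into the low modes. We therefore give the mode $m$ a weight equal to the rate of this leak. The resulting norm is essentially that of $H^{-s-2}$, while $q$ has fewer than $s-\frac12$ derivatives. Both the quadratic term in $w$ and the effect of the damping on the basis are unbounded in this norm. Section \ref{sec:dist} removes the first by differentiation by parts, as in \cite{BIT}, and the second by a corrector supplied by an exact identity. Section \ref{sec:proof} concludes with a persistence argument.

\section{Mathematical Background and Notational Conventions}\label{sec:back}

\subsection{The Functional and Stochastic Setting}

Primes denote $x$-derivatives and $D$ denotes the Fr\'echet derivative. The pairing $\la f,g\ra=\frac1{2\pi}\int_0^{2\pi}fg\,\dd x$ is bilinear, and Sobolev norms are normalized accordingly. The norm of the sequence space $h^\alpha$ is $(\sum|n|^{2\alpha}|z_n|^2)^{1/2}$. We set
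\[
\ell=2\pi/d,\qquad\cS=\cS_d,\qquad\Zp=\Z\setminus d\Z,\qquad r=s-1,\qquad\kappa=N-r\in(0,\tfrac12).
\]
Let $\sP$ and $\sP^\perp$ be the projections onto the frequencies in $d\Z$ and in $\Zp$. Functions in the range of $\sP^\perp$ are called transverse.

Put $v=-u/6$ and rename $A$. Enumerate the functions $b_k\cos dkx$, $b_k\sin dkx$ as $\sigma_j$. Then
\begin{equation}\label{eq:v}
\dd v=(\cK(v)-\gamma v)\,\dd t+A\sqrt\gamma\sum_j\sigma_j\,\dd W_j,\qquad\cK(v)=-v'''+6vv'.
\end{equation}
By \cite[Proposition 2.6]{GMR} this equation is well posed in $H^m$ for $2\le m\le N$, and $P_t$ is Feller on $H^2$. The $\sigma_j$ are orthogonal in $H^s$ with norms comparable to $1$. For $F$ of period $\ell$ and mean zero,
\begin{equation}\label{eq:cov}
\sum_j|\la\sigma_j,F\ra|^2\asymp\|F\|_{H^{-s}}^2 .
\end{equation}
The components $q=\sP v$ and $w=\sP^\perp v$ satisfy
\begin{align}
\dd q&=\big(\cK(q)+3\sP(w^2)'-\gamma q\big)\dd t+A\sqrt\gamma\sum_j\sigma_j\,\dd W_j,\label{eq:q}\\
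\partial_tw&=-w'''+6(qw)'-\gamma w+3\sP^\perp(w^2)'.\label{eq:w}
\end{align}
Since $|\partial_t\|w\|_{L^2}^2|\le(6\|q'\|_{L^\infty}+2\gamma)\|w\|_{L^2}^2$, both $\cS$ and its complement are invariant.

We write $\cF_t$ for the free KdV flow, and
\[
\cL F(v)=\frac{A^2}2\sum_jD^2F(v)[\sigma_j,\sigma_j]-DF(v)[v].
\]
On functions invariant under $\cF_t$, the generator of \eqref{eq:v} is $\gamma\cL$. We always take $A\ge1$ and $\gamma\le1$.

\subsection{Lyapunov Structure}

\begin{Lem}\label{lem:lyap}
There is a smooth, weakly lower semicontinuous, $\cF_t$-invariant function $\Theta\ge2$ on $H^N$, bounded on bounded sets, such that
\begin{gather*}
\|v\|_{L^2}^2\le C\Theta,\qquad\|v\|_{H^N}\le\Theta^C,\qquad\Theta(\sP v)\le C\Theta(v),\qquad c\Theta-C\le D\Theta[v]\le C\Theta,\\
|D\Theta[\sigma]|\le C\Theta^{1/2}\|\sigma\|_{H^N},\qquad|D^2\Theta[\sigma,\sigma]|\le C\|\sigma\|_{H^N}^2 .
\end{gather*}
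For a small $\eta>0$, the function $\Psi=\exp(\eta\Theta/A^2)$ satisfies
\begin{equation}\label{eq:Psi}
P_t\Psi^k\le e^{-\gamma t}\Psi^k+C,\qquad k=1,2.
\end{equation}
The constants do not depend on $A$ or $\gamma$.
\end{Lem}

\begin{proof}
Following \cite{GMR}, let $K_N=\mathcal I_N+a(1+\|v\|_{L^2}^2)^p$, where $\mathcal I_N=\|\partial^Nv\|_{L^2}^2+\cdots$ is the $N$th polynomial integral of KdV. It\^o's formula holds for $K_N$ \cite[Lemma 3.5]{GMR}. Consider the lower order part of $\mathcal I_N$, its derivative in the direction $v$, and its first two derivatives in unit directions of $H^N$. By \cite[Proposition 2.4 and Section 3.2]{GMR}, all are $O((1+\|\partial^Nv\|_{L^2})^{\varrho}(1+\|v\|_{L^2})^C)$ with $\varrho<2$. For large $a,p$ they are therefore $O(K_N^{1-1/p})$, and $K_N\asymp\|v\|_{H^N}^2+(1+\|v\|_{L^2}^2)^p$. It follows that
\[
\|DK_N\|\le CK_N^{1-1/(2p)},\qquad\|D^2K_N\|\le CK_N^{1-1/p},\qquad K_N-C\le DK_N[v]\le CK_N .
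\]
Take $\Theta=K_N^{1/p}$. For small $\eta$ we get $\cL\Psi^k\le\Psi^k(C-c\Theta/A^2)\le-\Psi^k+C$, which gives \eqref{eq:Psi}.
\end{proof}

The sets $\{\Theta\le\rho\}$ are compact in $H^r$. On them the topologies of $L^2$ and $H^r$ agree, and $\cF_t$ is continuous.

\emph{Convention on constants.} The symbol $\fc$ stands for a bound of the form $\exp(C\sqrt\Theta)$, where $C$ may change from line to line. No constant depends on $\gamma$. Constants may depend on $A$, except in Lemmas \ref{lem:lyap} and \ref{lem:bloch} and in Sections \ref{sec:phase} and \ref{sec:narrow}. For fixed $A$, each $\fc$ is bounded by a multiple of $\Psi^{1/2}$.

\subsection{Birkhoff Coordinates}

We use the following results of Kappeler and P\"oschel \cite{KP}, rescaled to period $2\pi$. For (B1) and (B2) see also \cite[Section 1]{KM}, where the asymptotics of $\omega_n$ are proved. Statement (B3) is \cite[Theorem 7.3]{KP}.
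\begin{itemize}
\item[(B1)] There is a map $\Phi=(\zeta_n)_{n\ne0}$, with $\zeta_{-n}=\bar\zeta_n$, that is a real analytic diffeomorphism $H^t\to h^{t+1/2}$ for every $t\ge0$. Its differential at $0$ is a weighted Fourier transform. Translation by $x_0$ multiplies $\zeta_n$ by $e^{inx_0}$, because $\|v\|_{L^2}^2$ is a multiple of $\sum_{n\geq1}n|\zeta_n|^2$.
\item[(B2)] The flow $\cF_t$ multiplies $\zeta_n$ by $e^{i\omega_nt}$. The frequencies $\omega_n=-\omega_{-n}$ are real analytic functions of the actions $I_j=|\zeta_j|^2$ on the cone $\{I_j\ge0,\ \sum j^3I_j<\infty\}$. For each $I$ we have $\omega_n-n^3\to0$ as $n\to\infty$. At $I=0$, $\omega_n=n^3$ and $\partial\omega_n/\partial I_j=-c\,\delta_{nj}$ for $n,j\geq1$, with $c\ne0$.
\item[(B3)] $I_n$ is the squared length of the $n$th gap in the periodic and antiperiodic spectrum of $-\partial^2+v$ on $[0,2\pi]$, multiplied by a positive continuous function of $v$.
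\end{itemize}
By (B1), $v$ has period $\ell$ if and only if $\zeta_n(v)=0$ for all $n\in\Zp$.

\section{Floquet Coordinates for Transverse Perturbations}\label{sec:floquet}

Throughout this section $q\in\cS\cap H^N$ and $n,m\in\Zp$. We introduce coordinates that diagonalize the linearized KdV flow, and we estimate how they vary with $q$.

\subsection{Squared Bloch Waves}

Let $\lambda_n=\lambda_{-n}$ be the point of the spectrum of $-\partial^2+q$ on the line with quasimomentum $|n|/2$. It lies inside a band, and it is the position of the closed $|n|$th gap in (B3). Let $\psi_n$ be the Bloch wave with
\[
-\psi_n''+q\psi_n=\lambda_n\psi_n,\qquad\psi_n(x+\ell)=e^{in\ell/2}\psi_n(x),\qquad\la\psi_n,\bar\psi_n\ra=1,\qquad\psi_n(0)>0 .
\]
Then $\psi_{-n}=\bar\psi_n$. The current $\operatorname{Im}(\bar\psi_n\psi_n')$ is a nonzero constant, so $\psi_n$ has no zeros. By continuity from $q=0$ the current has the sign of $n$. We denote its modulus by $g_n$ and set
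\[
\varphi_n=\psi_n^2,\qquad f_n=g_n^{-1/2}\varphi_n=|n|^{-1/2}e^{inx}F_n .
\]

\begin{Lem}\label{lem:bloch}
\begin{itemize}
\item[(i)] We have $|\lambda_n-n^2/4|\le\|q\|_{L^\infty}$, and $\|\psi_n\|_{L^\infty}$, $|n|^{-1}\|\psi_n'\|_{L^\infty}$, $n^{-2}\|\varphi_n\|_{H^2}$ are at most $\Theta^C$. If $|n|\ge\Theta^C$, then $|n|/4\le g_n\le|n|$ and $\|e^{-inx}\varphi_n-1\|_{H^r}\le\Theta^C/|n|$.
\item[(ii)] We have $g_n\ge|n|/\fc$ and $|\lambda_n-\lambda_m|\ge|n^2-m^2|/\fc$.
\item[(iii)] Let $t\in\{1,r\}$. The functions $\lambda_n$ and $F_n$ extend analytically to the complex $\ell$-periodic mean zero potentials within distance $1/\fc$ of $q$ in $H^t$. There the lower bound on $|\lambda_n-\lambda_m|$ persists, and
\[
|\lambda_n-n^2/4|\le\fc,\qquad\|F_n-\sqrt2\|_{H^t}\le\fc/|n|,\qquad\|F_n\|_{H^{t+1}}\le\fc .
\]
\end{itemize}
\end{Lem}

\begin{proof}
The first bound is the min-max principle for the given Floquet multiplier. For large $n$, seek an eigenfunction $e^{inx/2}(1+p)$ with $p$ of period $\ell$ and mean zero. The equation becomes
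\[
\big(j(j+n)-\la q,p\ra\big)\hat p(j)=-\widehat{q(1+p)}(j),\qquad j\in d\Z\setminus\{0\}.
\]
Since $n\notin d\Z$, we have $|j(j+n)|\ge\max(|j|,|n|/2)$. For $|n|\ge C(1+\|q\|_{H^t})$ the contraction principle gives a solution, analytic in complex $q$, with $\|p\|_{H^t}\le C\|q\|_{H^t}/|n|$ and $\|p\|_{H^{t+1}}\le C\|q\|_{H^t}$. After normalization this proves the claims on $\psi_n$, $g_n$ and $F_n$ for $|n|\ge\Theta^C$. The separation in (ii) follows from the first bound when $\max(|n|,|m|)\geq\Theta^C$.

Let $|n|\le\Theta^C$. Elliptic regularity gives (i). Let $\Delta(\lambda)$ be the discriminant over one period $\ell$. The spectrum lies above $-C(1+\|q\|_{L^2}^{4/3})$. Hence the usual bounds for the fundamental solutions \cite[Chapter 1]{PT} give $|\partial_\lambda\Delta|\le\fc$ between the bottom of the spectrum and $\Theta^C$. Differentiating the relation $\Delta=2\cos(\ell\cdot\text{quasimomentum})$ gives $g_n=\ell|\sin(n\ell/2)|/|\partial_\lambda\Delta(\lambda_n)|$. Between consecutive points $\lambda_n$, the total variation of $\Delta$ is at least a constant depending only on $d$. This proves (ii).

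Thus, for its multiplier, $\lambda_n$ is a simple eigenvalue at distance at least $1/\fc$ from the others, and $|\psi_n|\ge g_n/\|\psi_n'\|_{L^\infty}\ge1/\fc$. Analytic perturbation theory and elliptic regularity give (iii). In the normalizations, $\bar\psi_n$ is replaced by $\psi_{-n}$ for complex potentials.
\end{proof}

We shall use the Cauchy estimates for these analytic functions without comment. Put $\cT_\sigma g=4\sigma g'+2\sigma'g$. This operator is skew for $\la\cdot,\cdot\ra$, and
\begin{equation}\label{eq:third}
(-\partial^3+\cT_q-4\lambda_n\partial)f_{\pm n}=0 .
\end{equation}
Hence $\la f_m',f_{-n}\ra=0$ if $|m|\ne|n|$. A direct computation for $m=\pm n$ then gives
\begin{equation}\label{eq:biorth}
\la f_m',f_{-n}\ra=2i\sgn(m)\,\delta_{nm}.
\end{equation}
The coordinates of a transverse function $w$ are $z_n(q,w)=\la w,f_{-n}\ra$. For real $w$ they satisfy $z_{-n}=\bar z_n$. For a family of functions $G=(G_n)$ define the matrix
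\[
\sM(G)_{nm}=\frac{\la f_m,G_n\ra}{8i\sgn(m)(\lambda_m-\lambda_n)}\quad\text{if }|m|\ne|n|,\qquad\sM(G)_{n,\pm n}=0 .
\]

\begin{Lem}\label{lem:basis}
\begin{itemize}
\item[(i)] For $0\le t\le N$, $\|z(q,w)\|_{h^{t+1/2}}\le\fc\|w\|_{H^t}$.
\item[(ii)] For $|t|\le2$, every transverse $w\in H^t$ equals $\sum_mz_mf_m'/(2i\sgn m)$, and $\|w\|_{H^t}\le\fc\|z\|_{h^{t+1/2}}$.
\item[(iii)] For $0\le t\le N$, $|(\sM(G)z)_n|\le\fc\,|n|\,\|G_n\|_{H^t}\|z\|_{h^{-t-5/2}}$.
\end{itemize}
Parts (i) and (iii) hold also on the complex $H^r$-ball of Lemma \ref{lem:bloch}.
\end{Lem}

\begin{proof}
Peetre's inequality gives $\|e^{imx}F\|_{H^{t}}\le C|m|^{t}\|F\|_{H^{|t|}}$ for real $t$. So
\[
\big|\,|m|^{1/2}\la w,f_{-m}\ra-\sqrt2\,\hat w(m)\big|\le\fc\,|m|^{-1-\min(t,r)}\|w\|_{H^t}.
\]
Multiplied by $|m|^t$, the right side is square summable because $t<r+\frac12$. This proves (i).

Likewise $\|f_m'-\sqrt2\,im|m|^{-1/2}e^{imx}\|_{H^t}\le\fc|m|^{t-1/2}$ for $|t|\le2$. So the series in (ii), as a map from $h^{t+1/2}$ to transverse functions in $H^t$, differs from the weighted Fourier series by an operator of Hilbert--Schmidt norm at most $\fc$. It is therefore Fredholm of index zero. It is injective by \eqref{eq:biorth}, hence onto.

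For (iii), note that $|\lambda_m-\lambda_n|^{-1}\le\fc|n|m^{-2}$, and apply Cauchy--Schwarz and (i).
\end{proof}

\subsection{Variation of the Basis}\label{sec:var}

The Lax equation $\partial_t\psi=(2q+4\lambda)\psi'-q'\psi$, together with \eqref{eq:third}, gives
\begin{equation}\label{eq:lax}
Df_n[\cK(q)]=-f_n'''+6qf_n'-i\Omega_nf_n
\end{equation}
for real numbers $\Omega_n(q)=-\Omega_{-n}(q)$, which account for our choice of phase. So the linearized KdV equation $\partial_tw=-w'''+6(qw)'$ becomes $\partial_tz=i\Omega z$, where $\Omega=\operatorname{diag}(\Omega_n)$.

The effect on $z$ of the noise and damping in \eqref{eq:q} is described by the matrices
\[
X[\sigma]_{nm}=\frac{\la f_m',Df_{-n}[\sigma]\ra}{2i\sgn m},\qquad X_j=A\,X[\sigma_j],\qquad Y_{nm}=\frac{\la f_m',\cL f_{-n}\ra}{2i\sgn m}.
\]
Differentiate \eqref{eq:third} once and twice with respect to $q$, and pair with $f_m$. For the entries with $|m|\ne|n|$ we obtain
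\begin{equation}\label{eq:XY}
\begin{gathered}
X[\sigma]=\sM(\cT_\sigma f_{-n}),\qquad Y=A^2\sM(G)-\sM(4qf_{-n}')-\sM(2q'f_{-n}),\\
G_n=\sum_j\big(\cT_{\sigma_j}-4D\lambda_n[\sigma_j]\partial\big)Df_{-n}[\sigma_j].
\end{gathered}
\end{equation}

We work in the space $E$ of sequences $z\in h^{-s-3/2}$ with $z_{-n}=\bar z_n$. The last term of $Y$ is too rough for us to bound on $E$. However, it is an exact derivative along the KdV flow. Indeed, \eqref{eq:lax} gives
\[
D\la f_m,f_{-n}\ra[\cK(q)]=-6\la f_m,q'f_{-n}\ra+i(\Omega_n-\Omega_m)\la f_m,f_{-n}\ra ,
\]
and the $\lambda_n$ are conserved. So, with $S=\sM(f_{-n})$,
\begin{equation}\label{eq:Sdot}
\dot S:=DS[\cK(q)]-i[\Omega,S]=-6\,\sM(q'f_{-n}).
\end{equation}
We define $B$ by
\begin{equation}\label{eq:B}
-1+Y=B+\tfrac13\dot S .
\end{equation}
Thus $B$ is $-1+Y$ with the rough term deleted. In particular $B_{nn}=-1+Y_{nn}$.

\begin{Lem}\label{lem:ops}
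On the complex $H^r$-ball of Lemma \ref{lem:bloch}, the following depend analytically on $q$ and have norm at most $\fc$:
\begin{itemize}
\item[(i)] $z\mapsto(X_jz)_j$ from $E$ to $\ell^2(E)$; $B:E\to E$; and $(\Omega_n-n^3)_n\in\ell^\infty$;
\item[(ii)] $S:E\to h^{-s-1/2}$; $S:h^{-N-5/2}\to E$; and $\dot S:h^{-s-1/2}\to E$.
\end{itemize}
Moreover $|S_{nm}|\le\fc|n^2-m^2|^{-1}$ on the complex $H^1$-ball.
\end{Lem}

\begin{proof}
By Lemma \ref{lem:bloch}, $\|f_n\|_{H^t}\le\fc|n|^{t-1/2}$ for $0\le t\le s$, and
\[
\|Df_n[\sigma]\|_{H^s}\le\fc|n|^{s-1/2}\|\sigma\|_{H^r},\qquad\|Df_n[\sigma]\|_{H^2}\le\fc|n|^{3/2}\|\sigma\|_{H^1}.
\]
The same lemma bounds the entries with $m=\pm n$: those of $X[\sigma]$ by $\fc\|\sigma\|_{H^1}$, and those of $Y$ by $\fc$.

For the other entries use $\|\cT_\sigma g\|_{H^r}\le C\|\sigma\|_{H^s}\|g\|_{H^2}+C\|\sigma\|_{H^2}\|g\|_{H^s}$. By Lemma \ref{lem:basis}(iii) with $t=r$, the functional $\sigma\mapsto(\sM(\cT_\sigma f_{-n})z)_n$ has norm at most $\fc|n|^{s+1/2}\|z\|_E$ on $H^s$. Bessel's inequality for the $\sigma_j$ gives
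\[
\sum_j\|\sM(\cT_{\sigma_j}f_{-n})z\|_E^2\le\fc\sum_n|n|^{-2s-3}|n|^{2s+1}\|z\|_E^2\le\fc\|z\|_E^2 .
\]
Next, $\sum_j(\|\sigma_j\|_{H^s}\|\sigma_j\|_{H^1}+\|\sigma_j\|_{H^2}\|\sigma_j\|_{H^r})$ is finite. So $G_n$ has $H^r$-norm at most $\fc|n|^{s-1/2}$, as does $qf_{-n}'$. The same summation bounds $B$.

Part (ii) is Lemma \ref{lem:basis}(iii) with $t=r$, $t=N$ and $t=r-1$ respectively. The last claim of the lemma is immediate from the definition of $S$.

Finally, multiply \eqref{eq:lax} by $e^{-inx}$ and take the mean. As $q$ has mean zero,
\[
i(\Omega_n-n^3)\la F_n,1\ra=6\la q,in(F_n-\sqrt2)+F_n'\ra-\la DF_n[\cK(q)],1\ra .
\]
The right side is at most $\fc$, and $|\la F_n,1\ra|\ge1$ for $|n|\ge\fc$. For the remaining $n$, pair \eqref{eq:lax} with $f_{-n}'$ and use \eqref{eq:biorth}.
\end{proof}

We also record the algebraic relations between these matrices. Let
\[
\varepsilon_{nm}=\sgn(nm),\qquad Q_{nm}=\sum_j|(X_j)_{nm}|^2,\qquad\cW_{nm}=\varphi_m\varphi_{-n}'-\varphi_m'\varphi_{-n}.
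\]
Differentiating \eqref{eq:biorth} gives the first relation below, and hence the second. Applying $\cL$ to \eqref{eq:biorth} with $m=n$, and expanding $Df_n'[\sigma_j]$ by Lemma \ref{lem:basis}(ii), gives the third:
\begin{equation}\label{eq:sympl}
X[\sigma]_{-m,-n}=-\varepsilon_{nm}X[\sigma]_{nm},\qquad Q_{nm}=Q_{mn}=Q_{-n,-m},\qquad2\operatorname{Re}Y_{nn}=-\sum_m\varepsilon_{nm}Q_{nm}.
\end{equation}
For $|m|\ne|n|$, an integration by parts in \eqref{eq:XY} yields
\begin{equation}\label{eq:Q}
Q_{nm}=\frac{A^2\sum_j|\la\sigma_j,\cW_{nm}\ra|^2}{16(\lambda_m-\lambda_n)^2g_ng_m}.
\end{equation}
If also $m\equiv n\pmod d$, then $\cW_{nm}$ has period $\ell$ and mean zero, so \eqref{eq:cov} applies to it.

\section{A Distance to the Symmetric Subspace}\label{sec:dist}

This section shows that, in suitable coordinates, the full nonlinear equation for $w$ is a small perturbation of a linear equation with bounded coefficients on $E$. We give $E$ the equivalent Hilbert norm
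\[
\|y\|^2=(y,y)=\sum_{n\in\Zp}c_n|y_n|^2,\qquad c_n=\min\{1,(R/|n|)^{2s+3}\}.
\]
The number $R\ge1$ will be fixed in Lemma \ref{lem:lower} as a power of $A$.

\begin{Prop}\label{prop:y}
There is $\vartheta>0$, and for each $\gamma\in(0,1]$ a map $v\mapsto y$ from $H^N$ to $E$, such that
\begin{equation}\label{eq:compare}
\|y\|\le\fc\|w\|_{L^2},\qquad\|w\|_{L^2}\le\fc\|y\|^{1/3}.
\end{equation}
Along solutions of \eqref{eq:v},
\begin{equation}\label{eq:y}
\dd y=(i\Omega y+\gamma By+R_0)\,\dd t+\sum_j(\sqrt\gamma X_jy+R_j)\,\dd W_j .
\end{equation}
Here $\Omega,B,X_j$ are evaluated at $q=\sP v$, and $R_0,R_j$ are functions of $v$ with
\[
\|R_0\|\le\fc(\gamma^2+\|y\|^\vartheta)\|y\|,\qquad\Big(\sum_j\|R_j\|^2\Big)^{1/2}\le\fc(\gamma^{3/2}+\|y\|^\vartheta)\|y\| .
\]
\end{Prop}

Put $V=\log\|y\|^2$ for $v\notin\cS$. Since $(y,i\Omega y)=0$, It\^o's formula shows that $V$ has quadratic variation rate at most $\fc$, and a drift $\fb=\fb(v)$ with
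\begin{equation}\label{eq:drift}
|\fb-\gamma\cA(q,y)|\le\fc(\gamma^2+\|y\|^\vartheta),
\end{equation}
where
\begin{equation}\label{eq:A}
\cA(q,y)=\frac{2(y,By)+\sum_j\|X_jy\|^2}{\|y\|^2}-\frac{2\sum_j(y,X_jy)^2}{\|y\|^4}.
\end{equation}
The function $\cA$ does not depend on $\gamma$. It is homogeneous of degree zero in $y$, and $|\cA|+|\fb|\le\fc$. We prove the proposition in two steps.

\subsection{Removal of the Quadratic Term}

Let $w_1=\partial^{-1}w$, $w_2=\partial^{-2}w$, $\xi_1=\sP^\perp w_1^2$ and $\xi_2=\partial^{-1}\sP^\perp w_2^2$. Write $L_qg=-g'''+6(qg)'-\gamma g$. We use \eqref{eq:w}, the identity $-2gg'''=-(g^2)'''+3(g'^2)'$, and the fact that $\sP^\perp$ commutes with multiplication by $q$. This gives
\begin{align*}
(\partial_t-L_q)(w-\xi_1)&=(6q'+\gamma)\xi_1-6\sP^\perp(w_1\sP^\perp w^2),\\
\partial_t\xi_2&=3\xi_1-(\sP^\perp w_2^2)''-2\gamma\xi_2+2\partial^{-1}\sP^\perp\big(w_2\,\partial^{-1}(6qw+3\sP^\perp w^2)\big).
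\end{align*}
Set
\[
\mathfrak e=\|w\|_{H^{-2}}\|w\|_{H^{-1}}+\|w\|_{H^2}^3 .
\]
Then $\|\xi_2\|_{L^2}\le C\|w\|_{H^{-2}}^2$ and $\|\partial_t\xi_2-3\xi_1\|_{H^{-3}}\le\fc\,\mathfrak e$.

Let $\chi_0$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. For a large constant $C_1$ put
\[
\chi=\chi_0\big(e^{2C_1\sqrt\Theta}\|w\|_{L^2}^2\big),\qquad\tilde w=w-\chi\xi_1,\qquad\hat w=\tilde w-\chi\,(2q'+\gamma/3)\xi_2 .
\]
Let $\tilde z=z(q,\tilde w)$ and $z=z(q,\hat w)$.

For $t\in\{-2,-1,0,2\}$ we have $\|\xi_1\|_{H^t}\le C\|w\|_{L^2}\|w\|_{H^t}$. For negative $t$ this follows from $\|w_1\|_{L^2}^2\le\|w\|_{L^2}\|w\|_{H^{-2}}$. So $\|w\|_{H^t}\le2\|\tilde w\|_{H^t}$ when $C_1$ is large. Since $\|\tilde z\|_{h^{N+1/2}}\le\fc$, Lemma \ref{lem:basis} and interpolation give
\begin{equation}\label{eq:interp}
\|w\|_{H^t}\le\fc\|\tilde z\|^{(N-t)/(N+s+2)},\qquad t\in\{-2,-1,0,2\}.
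\end{equation}
By \eqref{eq:H}, both $2N+3$ and $3(N-2)$ exceed $N+s+2$. Hence $\mathfrak e\le\fc\|\tilde z\|^{1+\vartheta}$ for some $\vartheta>0$. In particular
\[
\|z-\tilde z\|\le\chi\fc\|\tilde z\|^{1+\vartheta}\le\chi\fc\|w\|_{L^2}^\vartheta\|\tilde z\| .
\]
These bounds $\fc$ do not depend on $C_1$. So we may fix $C_1$ such that $\|z-\tilde z\|\le\frac12\|\tilde z\|$. Then \eqref{eq:compare} holds with $z$ in place of $y$, and $\mathfrak e\le\fc\|z\|^{1+\vartheta}$.

We claim that $\dd\hat w=(L_q\hat w+e_0)\dd t+\sum_je_j\dd W_j$ with
\begin{equation}\label{eq:e}
\|e_0\|_{H^{-3}}+\Big(\sum_j\|e_j\|_{H^{-3}}^2\Big)^{1/2}\le\fc\|z\|^{1+\vartheta}.
\end{equation}
Where $\|w\|_{L^2}<e^{-C_1\sqrt\Theta}$, we have $\chi=1$ and the terms $(6q'+\gamma)\xi_1$ cancel. Every other term is cubic, or contains $\partial_t\xi_2-3\xi_1$, or is $\xi_2$ multiplied by smooth coefficients and differentiated at most three times. The last class includes the terms produced by $\dd q'$. All of these are $O(\fc\,\mathfrak e)$. In the complementary region $\|z\|\ge1/\fc$ by \eqref{eq:interp}, while the left side of \eqref{eq:e} is at most $\fc$. This proves the claim.

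Now apply It\^o's formula to $z_n=\la\hat w,f_{-n}(q)\ra$, using \eqref{eq:q}, \eqref{eq:lax} and \eqref{eq:B}. The functions $f_n$ and $Df_n[\sigma]$ have $H^3$-norms at most $\fc|n|^3$ and $\fc|n|^3\|\sigma\|_{H^r}$. So the terms involving $e_0,e_j$ are $O(\fc\|z\|^{1+\vartheta})$ in $E$. So is the term $\la\hat w,Df_{-n}[3\sP(w^2)']\ra$, which is bounded by $\fc\|w\|_{H^2}^3$ uniformly in $n$. Therefore
\begin{equation}\label{eq:z}
\dd z=\Big(i\Omega z+\gamma Bz+\frac\gamma3\dot Sz+Z_0\Big)\dd t+\sum_j(\sqrt\gamma X_jz+Z_j)\dd W_j,
\end{equation}
with $\|Z_0\|+(\sum_j\|Z_j\|^2)^{1/2}\le\fc\|z\|^{1+\vartheta}$.

\subsection{The Corrector for the Damping}

It remains to remove $\dot S$. For a large constant $C_2$ let
\[
M=\big(\gamma e^{C_2\sqrt\Theta}\big)^{1/\kappa},\qquad\Pi=\operatorname{diag}\big(1-\chi_0(|m|/M)\big),\qquad\Gamma=\tfrac13S\Pi .
\]
By Lemma \ref{lem:ops}, $\Gamma$ has norm at most $\fc\min(1,M^{-\kappa})$ on both $E$ and $h^0$. Choose $C_2$ so that $\gamma\Gamma$ has norm at most $\frac12$ on both spaces, and define $y$ by
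\[
z=(1+\gamma\Gamma)y .
\]
Then $\|y\|\asymp\|z\|$, which gives \eqref{eq:compare}. Also $\|y\|_{h^0}\le\fc\|w\|_{L^2}$.

The processes $q$, $\hat w$ and $\Theta(v)$ are semimartingales in $H^1$, $L^2$ and $\R$, and $y\in h^0$ is a smooth function of them. So It\^o's formula applies. Because $\Theta$ is conserved by KdV,
\[
\dd\Gamma=\tfrac13\big(DS[\cK(q)]+DS[3\sP(w^2)']\big)\Pi\,\dd t+\gamma\Gamma_0\,\dd t+\sqrt\gamma\sum_j\Gamma_j\,\dd W_j .
\]
The operator norms on $E$ satisfy $\|\Gamma_0\|+\sum_j\|\Gamma_j\|^2\le\fc$. This follows from the analyticity of $S$ on $H^r$ and the bounds on $\Theta$ in Lemma \ref{lem:lyap}. The last claim of Lemma \ref{lem:ops} gives
\[
\|DS[3\sP(w^2)']\Pi y\|\le\fc\|w\|_{H^2}^2\|y\|_{h^0}\le\fc\|y\|^{1+\vartheta}.
\]
Insert $z=(1+\gamma\Gamma)y$ in \eqref{eq:z}. The martingale part of $y$ has the form claimed in \eqref{eq:y}. Up to errors allowed in $R_0$, the drift of $y$ multiplied by $1+\gamma\Gamma$ equals
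\[
(1+\gamma\Gamma)(i\Omega y+\gamma By)+\frac\gamma3\Big(i[\Omega,S]\Pi-DS[\cK(q)]\Pi+\dot S(1+\gamma\Gamma)\Big)y .
\]
By \eqref{eq:Sdot} the last term is $\frac\gamma3(\dot S(1-\Pi)+\gamma\dot S\Gamma)y$. As a map from $E$ to $h^{-s-1/2}$, $\Gamma$ has norm at most $\fc$, and $1-\Pi$ has norm at most $CM\le\gamma^2\fc$. Lemma \ref{lem:ops}(ii) shows that this term is $O(\fc\gamma^2\|y\|)$. Proposition \ref{prop:y} is proved.\qed

\section{Averaging and Positivity of the Transverse Drift}\label{sec:avg}

We now show that $\cA$ has a positive average along the free flow, whatever the direction $y$. The average in $q$ is taken with respect to any measure that could arise from steady states on $\cS$ as $\gamma\to0$.

\begin{Def}\label{def:adm}
A \emph{conserved test function} is a smooth $\cF_t$-invariant function on $H^3$ that has polynomial growth, together with its derivatives. A probability measure $\mu$ on $\cS\cap H^N$ is \emph{admissible} if it is $\cF_t$-invariant, $\int\Psi\,\dd\mu\le C_*$, and $\int\cL F\,\dd\mu=0$ for every conserved test function $F$. Here $C_*$ is a fixed constant, independent of $A$, supplied by Lemma \ref{lem:pi}.
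\end{Def}

Let $U_t(q)=\exp\big(i\int_0^t\Omega(\cF_{t'}q)\,\dd t'\big)$, and
\[
\alpha_T(q)=\inf_{y\ne0}\frac1T\int_0^T\cA\big(\cF_tq,U_t(q)y\big)\,\dd t .
\]
By Lemma \ref{lem:ops}, $|\alpha_T|\le\fc$, and $\alpha_T$ is $H^r$-continuous on each set $\cS\cap\{\Theta\le\rho\}$.

\begin{Thm}\label{thm:pos}
There is $A_0$ such that, for $A\ge A_0$ and every admissible $\mu$, we have $\int\alpha_T\,\dd\mu\ge1$ for all large $T$.
\end{Thm}

\subsection{The Average over Transverse Phases}\label{sec:phase}

Let $\bar\cA(q,y)$ be the average of $\cA(q,y)$ over independent rotations of the $y_n$, $n>0$. Put $x_n=2c_n|y_n|^2/\|y\|^2$. Then $x_{-n}=x_n$ and $\sum_{n>0}x_n=1$.

\begin{Lem}\label{lem:bar}
We have
\[
\bar\cA\ge-2+\sum_{n>0}x_nH_n,\qquad H_n=\sum_mQ_{nm}\Big(\frac{c_m}{c_n}-\sgn m\Big)(1-x_m).
\]
\end{Lem}

\begin{proof}
Let $a_n=|y_n|^2$ and $e_{nm}=c_n-\varepsilon_{nm}c_m$. By \eqref{eq:sympl}, the first numerator in \eqref{eq:A} has average
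\[
-2\|y\|^2+\sum_{n,m}c_nQ_{nm}(a_m-\varepsilon_{nm}a_n)=-2\|y\|^2+\frac12\sum_{n,m}Q_{nm}e_{nm}(a_m-\varepsilon_{nm}a_n).
\]
Again by \eqref{eq:sympl}, $2(y,X_jy)=\sum_{n,m}e_{nm}(X_j)_{nm}y_{-n}y_m$. The terms with $m=n$ vanish. Each other monomial occurs at most twice, and distinct monomials are orthogonal. So the second numerator has average at most $\sum Q_{nm}e_{nm}^2a_na_m$. Now use the identity
\[
\frac{e_{nm}(a_m-\varepsilon_{nm}a_n)}{\|y\|^2}-\frac{2e_{nm}^2a_na_m}{\|y\|^4}
=\frac12\Big(\frac{c_m}{c_n}-\varepsilon_{nm}\Big)x_n(1-x_m)+\frac12\Big(\frac{c_n}{c_m}-\varepsilon_{nm}\Big)x_m(1-x_n)
\]
and the symmetries of $Q$. The sums converge absolutely by Lemma \ref{lem:ops} and \eqref{eq:crude} below.
\end{proof}

Let $\epsilon=\exp(-A^{1/25})$. The potentials with a very narrow lowest band form the set
\[
\cG=\Big\{q:\ \Theta(q)\le A^5\ \text{ and }\ \min_x|\psi_k(x)|\le\epsilon\ \text{ for }0<k<d\Big\}.
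\]

\begin{Lem}\label{lem:lower}
Let $\theta=1/(32(s+1))$. If $R$ is a suitable fixed power of $A$ and $A$ is large, then for all $q$ and all $y\ne0$,
\[
\bar\cA(q,y)\ge\Lambda(q):=\epsilon^{-\theta/2}\mathbf 1_\cG(q)-A^C-A^2e^{C\sqrt\Theta}\mathbf 1_{\{\Theta>A^5\}}.
\]
\end{Lem}

\begin{proof}
Let $n>0$. Only the indices $m>\max(n,R)$ contribute negatively to $H_n$, so
\begin{equation}\label{eq:Hn}
H_n\ge\sum_{m<0}\frac{c_m}{c_n}Q_{nm}(1-x_m)-\sum_{m>\max(n,R)}Q_{nm}.
\end{equation}
By Lemma \ref{lem:bloch}, $|\cW_{nm}|\le\Theta^C(|n|+|m|)$. So \eqref{eq:Q} gives
\begin{equation}\label{eq:crude}
Q_{nm}\le A^2e^{C\sqrt\Theta}(|m|-|n|)^{-2},\qquad|m|\ne|n|.
\end{equation}
This settles the case $\Theta>A^5$. From now on $\Theta\le A^5$.

\emph{Step 1: two bounds on $Q$.} Choose a power $n_0\ge d$ of $A$ such that the large $n$ statements of Lemma \ref{lem:bloch}(i) hold for $|n|\ge n_0$, and $|\lambda_m-\lambda_n|\asymp|m^2-n^2|$ whenever $|m|\ge n_0$. Then
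\begin{equation}\label{eq:Qup}
Q_{nm}\le\frac{A^C}{g_n(m-n)^2}\qquad(0<n<m,\ m\ge n_0).
\end{equation}
For $|n|<n_0\le|m|$ we have $e^{-imx}\cW_{nm}=-im\varphi_{-n}+O(A^C)$ in $L^2$. Here $\|\varphi_n\|_{L^2}\ge1$ and $\|\varphi_n\|_{H^1}\le A^C$. So there is a power $m_0\ge2n_0$ of $A$ with the following property: for $|m|\ge m_0$, the part of $\cW_{nm}$ at frequencies below $2|m|$ has $L^2$-norm at least $|m|/2$. By \eqref{eq:cov} and \eqref{eq:Q},
\begin{equation}\label{eq:Qlow}
Q_{nm}\ge\frac{c\,|m|^{-2s-3}}{g_n}\qquad(|n|<n_0,\ |m|\ge m_0,\ m\equiv n\bmod d).
\end{equation}

\emph{Step 2: choice of $R$.} If $n\ge n_0$, the last sum in \eqref{eq:Hn} is at most $A^C$ by \eqref{eq:Qup}. If $n<n_0$ and $R\ge2m_0$, it is at most $A^C/(g_nR)$, with $C$ independent of $R$. In the latter case there are at least two indices $m\equiv n\pmod d$ in $[-2m_0,-m_0]$. One of them has $x_m\le\frac12$, and by \eqref{eq:Qlow} it contributes at least $c\,m_0^{-2s-3}/g_n$ to the first sum. Fix $R$ to be a power of $A$ so large that this is at least twice the last sum. Then
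\begin{equation}\label{eq:H1}
H_n\ge A^{-C}/g_n\qquad(0<n<n_0).
\end{equation}
Let $k=k(n)\in\{1,\dots,d-1\}$ satisfy $-k\equiv n\pmod d$. Keeping also the term $m=-k$, we get
\begin{equation}\label{eq:H2}
H_n\ge(1-x_k)\,Q_{n,-k}/c_n-A^C\qquad(n>0).
\end{equation}
In particular $H_n\ge-A^C$ for all $n$, which settles the case $q\notin\cG$.

\emph{Step 3: the case $q\in\cG$.} For $0<k<d$ we have $g_k\le\|\psi_k'\|_{L^\infty}\min|\psi_k|\le A^C\epsilon$. If one of these $k$ has $x_k\ge\frac12$, the claim follows from \eqref{eq:H1}. Suppose that none has. It suffices to prove $H_n\ge A^{-C}\epsilon^{-\theta}-A^C$ for every $n>0$.

If $g_n\le\epsilon^\theta$, then $n<n_0$ and \eqref{eq:H1} applies. If $n\ge m_0$, then \eqref{eq:Qlow} and the symmetry of $Q$ give $Q_{n,-k}/c_n\ge cR^{-2s-3}/g_k$, and \eqref{eq:H2} applies. This is the step that dictates the weights $c_n$.

There remains the case $n<m_0$ and $g_n>\epsilon^\theta$. Then $n>d$ and $A^{-C}\epsilon^\theta\le|\psi_n|\le A^C$ everywhere. The function $|\varphi_k/\varphi_n|$ takes a value above $A^{-C}$ and a value below $A^C\epsilon^{2-2\theta}$. Since $\cW_{n,-k}=-\varphi_{-n}^2(\varphi_{-k}/\varphi_{-n})'$, we get $\|\cW_{n,-k}\|_{L^\infty}\ge A^{-C}\epsilon^{4\theta}$. Also $\|\cW_{n,-k}\|_{H^1}\le A^C$. The inequality
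\[
\|F\|_{L^\infty}^{2s+2}\le C\|F\|_{H^{-s}}\|F\|_{H^1}^{2s+1}
\]
then gives $\|\cW_{n,-k}\|_{H^{-s}}^2\ge A^{-C}\epsilon^{1/2}$. By \eqref{eq:Q}, $Q_{n,-k}\ge A^{-C}\epsilon^{-1/2}$, and \eqref{eq:H2} applies again.
\end{proof}

\subsection{Narrow Bands Are Typical}\label{sec:narrow}

\begin{Lem}\label{lem:narrow}
If $A$ is large, every admissible $\mu$ satisfies $\mu(\cG)\ge\frac12$ and $\int\Lambda\,\dd\mu\ge2$.
\end{Lem}

\begin{proof}
Let $E_1\le E_2\le\cdots$ be the antiperiodic eigenvalues of $-\partial^2+v$ on $[0,2\pi]$, with real orthonormal eigenfunctions $e_i$. Put $\tau=A^{1/12}$ and
\[
F(v)=-\tau\log\sum_ie^{-E_i/\tau},\qquad\mathcal Z(v)=\sum_ie^{-(E_i-E_1)/\tau}.
\]
The free energy $F$ is a conserved test function. With $\bar\sigma=DF[\sigma]$, Duhamel's formula gives
\begin{equation}\label{eq:D2F}
-D^2F[\sigma,\sigma]=\frac1{\tau\mathcal Z}\sum_{i,k}\la e_i,(\sigma-\bar\sigma)e_k\ra^2\int_0^1e^{-(aE_i+(1-a)E_k-E_1)/\tau}\,\dd a .
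\end{equation}

\emph{Step 1: the Hessian is small on average.} By \eqref{eq:D2F}, $F$ is concave, so $-DF[v]\le F(v)-F(2v)$. Testing with $e^{ix/2}$ gives $F(v)\le E_1\le\frac14$. The inequality $-\partial^2+2v\ge-\frac12\partial^2-C\|v\|_{L^2}^{4/3}$ gives $-F(2v)\le C\|v\|_{L^2}^{4/3}+C\tau\log\tau$. Moreover $\int\|v\|_{L^2}^2\,\dd\mu\le CA^2$. In the identity $\int\cL F\,\dd\mu=0$ all second derivatives have the same sign. Keeping only $\sigma=\cos dx$, we obtain
\begin{equation}\label{eq:hess}
\int|D^2F[\sigma,\sigma]|\,\dd\mu\le CA^{-2/3}.
\end{equation}

\emph{Step 2: a bound on $\mathcal Z$.} The function $e_i$ has at least $i-1$ nodal intervals on the circle. On a nodal interval $J$, Lyapunov's inequality gives $\int_J(E_i-v)_+\ge4/|J|$. Summing, $\int_0^{2\pi}(E_i-v)_+\ge c(i-1)^2$. So $E_i\ge ci^2$ for $i\ge C(1+\|v\|_{L^2}^{1/2})$, and
\begin{equation}\label{eq:Zb}
\mathcal Z\le C\big(\tau^{1/2}+\|v\|_{L^2}^{1/2}\big).
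\end{equation}

\emph{Step 3: a barrier exists.} Let $J_\pm$ be arcs of length $2\pi/(3d)$ on which $\pm\cos dx\ge\frac12$. Let $\mathcal B$ be the event that the lowest Dirichlet eigenvalues of $-\partial^2+v$ on $J_+$ and on $J_-$ are both at most $E_1+\tau$. On $\mathcal B$, let $e_\pm$ be the normalized Dirichlet ground states, extended by zero. For one of the signs, $|\la e_\pm,(\sigma-\bar\sigma)e_\pm\ra|\ge\frac12$.

Let $\Pi_0$ be the spectral projection onto $[E_1,E_1+256\tau]$. Then $\|(1-\Pi_0)e_\pm\|_{L^2}\le\frac1{16}$. Since $|\sigma-\bar\sigma|\le2$, the operator $\Pi_0(\sigma-\bar\sigma)\Pi_0$ has norm at least $\frac14$. So \eqref{eq:D2F} gives $|D^2F[\sigma,\sigma]|\ge c/(\tau\mathcal Z)$ on $\mathcal B$. By \eqref{eq:hess} and \eqref{eq:Zb},
\[
\mu(\mathcal B)\le\mu\big(\|v\|_{L^2}>A^{13/12}\big)+C\tau A^{13/24}A^{-2/3}\le CA^{-1/24}.
\]

\emph{Step 4: decay in the barrier.} Let $q\in\cS\setminus\mathcal B$, and let $J$ be an arc whose Dirichlet eigenvalue exceeds $E_1+\tau$. Testing with $e^{ikx/2}$ times the periodic ground state gives $\lambda_k\le E_1+d^2/4\le E_1+\tau/2$ for $0<k<d$. For real Lipschitz $\phi$ vanishing outside $J$, the equation for $\psi_k$ gives
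\[
\frac\tau2\|\phi\psi_k\|_{L^2}^2\le\|(\phi\psi_k)'\|_{L^2}^2+\la q-\lambda_k,|\phi\psi_k|^2\ra=\|\phi'\psi_k\|_{L^2}^2 .
\]
Take $\phi=\exp(\frac14\sqrt\tau\operatorname{dist}(x,J^c))-1$, for which $\phi'^2\le\frac\tau8(\phi^2+1)$. Then $\|\phi\psi_k\|_{L^2}\le1$, so $\min|\psi_k|\le Ce^{-c\sqrt\tau}\le\epsilon$. Since $\mu(\Theta>A^5)\le C_*e^{-\eta A^3}$, we conclude that $\mu(\cG)\ge\frac12$. Finally,
\[
\int\Lambda\,\dd\mu\ge\frac12\epsilon^{-\theta/2}-A^C-C_*A^2\sup_{\rho\ge A^5}e^{C\sqrt\rho-\eta\rho/A^2},
\]
which tends to infinity with $A$.
\end{proof}

\subsection{Resonances Have Measure Zero}

For $n\in\Zp$ put $\delta_n=\omega_n-n^3$, and put $\delta_\infty=0$. We call $q\in\cS\cap H^N$ \emph{nonresonant} if the following two conditions hold.
\begin{itemize}
\item[(N1)] $\sum_jk_j\omega_j+\delta_{n_1}+\dots+\delta_{n_4}\notin\Z$ for every nonzero, finitely supported integer vector $k=(k_j)_{j\in d\mathbb N}$ and all $n_i\in\Zp\cup\{\infty\}$.
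\item[(N2)] $\omega_{n_1}+\dots+\omega_{n_4}\ne0$ whenever $n_i\in\Zp$ and $n_1^3+\dots+n_4^3\ne0$.
\end{itemize}

\begin{Lem}\label{lem:nonres}
If $\mu$ is admissible, then $\mu$-almost every $q$ is nonresonant.
\end{Lem}

\begin{proof}
We adapt the local time argument of \cite[Chapter 5]{KS}. Let $\chi\ge0$ be a smooth, compactly supported function of the coercive integral $K_3$, defined like $K_N$. Its support is relatively compact in $H^1$. Let $G$ be a smooth $\cF_t$-invariant function on $H^1$, and write $|\nabla G|^2=\sum_j|DG[\sigma_j]|^2$. For smooth $\phi$, the product $\chi\,\phi(G)$ is a conserved test function. So
\begin{equation}\label{eq:loc}
\Big|\int\chi\Big(\phi'(G)\cL G+\frac{A^2}2\phi''(G)|\nabla G|^2\Big)\dd\mu\Big|\le C\int_{\operatorname{supp}\chi}\big(|\phi(G)|+|\phi'(G)||\nabla G|\big)\dd\mu .
\end{equation}
Take $\phi(0)=\phi'(0)=0$, with $0\le\phi''\le1$, $\phi''(0)=1$, and $\phi''$ supported in $[-\delta,\delta]$. Letting $\delta\to0$ and varying $\chi$ gives
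\begin{equation}\label{eq:level}
\mu(G=0,\ \nabla G\ne0)=0 .
\end{equation}

Next let $G=I_j$ with $j\in d\mathbb N$. On the support of $\chi$ we have $|\nabla I_j|^2\le CI_j$. Choose $\phi$ with $\phi(0)=0$, $\phi'(0)=1$, $0\le\phi'\le1$, $\phi'=0$ on $[\delta,\infty)$ and $|x\phi''(x)|\le\delta$. As $\delta\to0$, \eqref{eq:loc} gives $\int_{\{I_j=0\}}\chi\,\cL I_j\,\dd\mu=0$. On this set $\cL I_j=A^2\sum_i|D\zeta_j[\sigma_i]|^2$. This is positive, because the $\sigma_i$ span a dense subspace of $\cS$ and $\Phi$ restricts to a diffeomorphism on $\cS$. So almost surely $I_j>0$ for all $j\in d\mathbb N$. At such points, a smooth function of the actions has $\nabla G\ne0$ as soon as $\partial G/\partial I_j\neq0$ for some $j\in d\mathbb N$.

Each of the countably many conditions in (N1) and (N2) states that an analytic function $G$ of $(I_j)_{j\in d\mathbb N}$ does not vanish. By (B2), $G\not\equiv0$: its value or a first derivative at $I=0$ is nonzero. The cone of actions is connected, and finitely supported sequences are dense in it. So at each zero of $G$ there are a multi-index $\beta$ and an index $j$ with $\partial^\beta G=0$ and $\partial_j\partial^\beta G\ne0$. Apply \eqref{eq:level} to the countably many functions $\partial^\beta G$.
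\end{proof}

\subsection{Uniform Averaging and Proof of Theorem \ref{thm:pos}}

\begin{Lem}\label{lem:avg}
If $q$ is nonresonant, then
\[
\lim_{T\to\infty}\ \sup_{y\ne0}\Big|\frac1T\int_0^T(\cA-\bar\cA)\big(\cF_tq,U_t(q)y\big)\,\dd t\Big|=0 .
\]
\end{Lem}

\begin{proof}
\emph{Step 1: linear phases.} Let $w$ be transverse and $n\in\Zp$. On the span of $\psi_n,\psi_{-n}$, the matrix of multiplication by $w$ has zero diagonal, and its off-diagonal entries are $\la w,\varphi_{\pm n}\ra$. So the $|n|$th gap of $q+tw$ has length $2|t||\la w,\varphi_{-n}\ra|+O(t^2)$. By (B3), $|D\zeta_n(q)w|$ is a positive multiple of $|z_n(q,w)|$, the factor being independent of $w$. Hence $D\zeta_n(q)w$ is a complex multiple of $z_n$ or of $\bar z_n$. The first alternative holds at $q=0$, and so everywhere by connectedness:
\[
D\zeta_n(q)w=\beta_n(q)z_n(q,w).
\]
Both $D\Phi(q)$ and $z(q,\cdot)$ are isomorphisms from the transverse part of $L^2$ to $h^{1/2}(\Zp)$, and both are norm continuous in $q$. So the $\beta_n$ are equicontinuous, and locally bounded above and below, uniformly in $n$. Also $|\beta_n|$ is invariant under $\cF_t$ and translations, since $|D\zeta_n(q)w|$ and $|z_n|$ are.

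Put $\hat y_n=y_n\beta_n/|\beta_n|$. Parametrize the compact torus of potentials with the same actions as $q$ by the angles $\phi=(\phi_j)_{j\in d\mathbb N}$. The flow becomes
\[
\phi_j\mapsto\phi_j+\omega_jt,\qquad\hat y_n\mapsto e^{i\omega_nt}\hat y_n .
\]
On the invariant sphere $\|\hat y\|=1$, $\cA$ is the sum of a quadratic and a quartic form in $\hat y$. By Lemma \ref{lem:ops} these are bounded and norm continuous in $\phi$.

\emph{Step 2: translation invariance.} By \eqref{eq:B}, $\cA(q,z(q,w))$ is obtained by applying $\cL$ to the function $v\mapsto\log\|z(\sP v,\sP^\perp v)\|^2$ and subtracting $\frac23(z,\dot Sz)/\|z\|^2$. Neither operation depends on the phases chosen for the $\psi_n$. The covariance of the noise is translation invariant. So $\cA$ is invariant under $\phi_j\mapsto\phi_j+jx_0$, $\hat y_n\mapsto e^{inx_0}\hat y_n$.

\emph{Step 3: a gap in the frequencies.} Fej\'er means in $\phi$ converge in norm and preserve this invariance. So we may assume that $\cA-\bar\cA$ has finitely many harmonics $e^{ik\cdot\phi}$. For finitely supported $\hat y$, it is then a finite sum of terms $e^{ik\cdot\phi}\hat y_{n_1}\cdots\hat y_{n_p}$ with $p\in\{2,4\}$. The indices $n_i$ do not split into opposite pairs, because such terms belong to $\bar\cA$. Each term oscillates in time with frequency $k\cdot\omega+\sum_i\omega_{n_i}$. We claim that these frequencies are bounded away from zero, uniformly in the $n_i$.

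For $k\ne0$ this follows from (N1), since the set of all sums $\delta_{n_1}+\dots+\delta_{n_4}$ is compact. For $k=0$, Step 2 forces $\sum n_i=0$. Thus $p=4$, and
\[
\sum_in_i^3=-3(n_1+n_2)(n_1+n_3)(n_2+n_3)
\]
is nonzero and tends to infinity in modulus with $\max|n_i|$. Only finitely many of these frequencies lie in $[-1,1]$, and they are nonzero by (N2). This proves the claim.

Choose $\mathcal J\in L^1(\R)$ with integral one whose Fourier transform is supported in the gap. Convolution in time with $\mathcal J$ annihilates the integrand for finitely supported $\hat y$, and by density for all $\hat y$. If a bounded function $f$ satisfies $f*\mathcal J=0$, then
\[
\Big|\frac1T\int_0^Tf\,\dd t\Big|\le2\|f\|_{L^\infty}\int|\mathcal J(t)|\min(1,|t|/T)\,\dd t .
\]
This tends to zero, uniformly in $\hat y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
By Lemmas \ref{lem:lower}, \ref{lem:nonres} and \ref{lem:avg}, for $\mu$-almost every $q$,
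\[
\liminf_{T\to\infty}\Big(\alpha_T(q)-\frac1T\int_0^T\Lambda(\cF_tq)\,\dd t\Big)\ge0 .
\]
Both terms are dominated by $\fc$, which is integrable. Fatou's lemma, the invariance of $\mu$ and Lemma \ref{lem:narrow} give $\liminf_{T}\int\alpha_T\,\dd\mu\ge\int\Lambda\,\dd\mu\ge2$.
\end{proof}

\section{Instability of the Symmetric Subspace and Non-Uniqueness}\label{sec:proof}

We now prove Theorem \ref{thm:main} and Corollary \ref{cor:main}. By \eqref{eq:Psi}, the time averages started from $v_0\in H^N$ are tight in $H^2$. Their limit points are invariant by the Feller property. It remains to show that they do not charge $\cS$ when $v_0\notin\cS$.

\subsection{Almost Invariant Measures near the Subspace}

\begin{Lem}\label{lem:pi}
Suppose that, for some $v_0\in H^N\setminus\cS$, a limit point $\nu$ of the time averages has $\nu(\cS)>0$. Then for each $\delta\in(0,\gamma]$ there is a probability measure $\pi$ on $H^N\setminus\cS$ such that:
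\begin{itemize}
\item[(i)] $V\le-1/\delta$ holds $\pi$-almost surely;
\item[(ii)] $|\int P_tF\,\dd\pi-\int F\,\dd\pi|\le\delta$ for all $t\le1/\delta$ and all measurable $F$ with $|F|\le\Psi$;
\item[(iii)] $\int\fb\,\dd\pi\le\delta$;
\item[(iv)] $\int\Psi\,\dd\pi\le C_*$, where $C_*$ is independent of $A,\gamma,\delta$ and $v_0$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $v_t$ be the solution and $V_t=V(v_t)$. By \eqref{eq:Psi}, $\E\Psi(v_t)^2$ is bounded in $t$. The drift and quadratic variation rate of $V$ are at most $\fc$. So $\E|V_{t'+t}-V_{t'}|^2$ is bounded uniformly for $t'\ge0$ and $t\le1/\delta$.

For $a>0$, take a smooth $\varrho:\R\to[0,1]$ with $|\varrho'|\le a$, equal to $1$ near $-\infty$ and to $0$ on $[-1/\delta,\infty)$. Define the probability measure $\pi$ by
\[
\int F\,\dd\pi=\frac1{\mathfrak m\,T}\,\E\int_0^T\varrho(V_t)F(v_t)\,\dd t,
\]
where $\mathfrak m$ is the normalizing constant and $T$ runs through the sequence defining $\nu$. Then (i) holds.

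Choose $\rho$ such that $\Theta(v_t)>\rho$ has probability at most $\nu(\cS)/4$ for every $t$. By \eqref{eq:compare}, $\varrho(V)=1$ on the intersection of $\{\Theta\le\rho\}$ with an open neighbourhood of $\cS$. So $\mathfrak m\ge\nu(\cS)/2$ for large $T$, whatever $a$ is.

By the Markov property and a shift of time, the left side of (ii) is at most
\[
\frac1{\mathfrak m}\Big(a\sup_{t'}\E\big[|V_{t'+t}-V_{t'}|\,\Psi(v_{t'+t})\big]+\frac{2t}T\sup_{t'}\E\Psi(v_{t'})\Big).
\]
Apply It\^o's formula to $\phi(V_t)$, where $\phi(x)=-\int_x^\infty\varrho\le0$. This gives
\[
\mathfrak m\int\fb\,\dd\pi\le\frac{|\phi(V_0)|}T+a\sup_t\E\,\fc(v_t).
\]
Taking $a$ small and then $T$ large, we obtain (ii) and (iii). Finally, use (ii) with $F=\Psi$ and $t=1/\gamma$. By \eqref{eq:Psi}, $\int\Psi\,\dd\pi\le e^{-1}\int\Psi\,\dd\pi+C+1$, which gives (iv).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

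Fix $A\ge A_0$, with $A_0$ from Theorem \ref{thm:pos}. If the theorem fails, the hypothesis of Lemma \ref{lem:pi} holds along a sequence $\gamma_k\to0$. Let $\pi_k$ be the resulting measures for $\delta=\gamma_k^2$. By (i), $\|y\|^2\le\exp(-\gamma_k^{-2})$ almost surely under $\pi_k$. So \eqref{eq:drift}, (iii) and (iv) give
\begin{equation}\label{eq:neg}
\limsup_{k\to\infty}\int\cA(\sP v,y(v))\,\dd\pi_k\le0 .
\end{equation}
We shall contradict this.

\emph{Step 1: comparison with the free flow.} Fix $T$ and $\rho$. Consider solutions with $\gamma=\gamma_k$, $\Theta(v_0)\le\rho$ and $V(v_0)\le-\gamma_k^{-2}$, and put $q_0=\sP v_0$. We claim that, as $k\to\infty$,
\begin{equation}\label{eq:window}
\sup_{t\le T}\Big(|\Theta(v_t)-\Theta(v_0)|+\|v_t-\cF_tq_0\|_{H^r}+\frac{\|y_t-U_t(q_0)y_0\|}{\|y_0\|}\Big)\longrightarrow0
\end{equation}
in probability, uniformly in such $v_0$.

For the first term, the drift and quadratic variation rate of $\Theta$ are $O(\gamma_k\Theta)$. For the second, $v_0-q_0\to0$ in $L^2$ by \eqref{eq:compare}. The $L^2$ energy estimate for $v_t-\cF_tq_0-A\sqrt{\gamma_k}\sum\sigma_jW_j(t)$ gives convergence in $L^2$, and interpolation with $H^N$ gives it in $H^r$.

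For the third term, apply \eqref{eq:y} to $\exp(-i\int_0^t\Omega(\sP v_{t'})\,\dd t')y_t$. Stop when $\Theta$ reaches $\rho+1$ or $\|y_t\|$ reaches $2\|y_0\|$. Until then the drift and diffusion coefficients of this process are $o(\|y_0\|)$. It remains to replace $\Omega(\sP v_t)$ by $\Omega(\cF_tq_0)$. This is allowed by Lemma \ref{lem:ops}(i), which shows that the $\Omega_n$ are locally Lipschitz in $H^r$, uniformly in $n$.

\emph{Step 2: the limit is admissible.} By (iv), a subsequence of the $\pi_k$ converges weakly in $H^r$ to a measure $\mu$ with $\int\Psi\,\dd\mu\le C_*$. By \eqref{eq:compare}, $\mu$ is carried by $\cS$. Property (ii) for bounded Lipschitz functions on $L^2$, together with \eqref{eq:window}, shows that $\mu$ is $\cF_t$-invariant.

If $F$ is a conserved test function, then $P_1F-F=\gamma_k\int_0^1P_t\cL F\,\dd t$. Applying (ii) to both $F$ and $\cL F$ gives $\int\cL F\,\dd\pi_k=O(\gamma_k)$. Since $\cL F$ is continuous on $H^r$ with polynomial growth, $\int\cL F\,\dd\mu=0$. So $\mu$ is admissible.

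\emph{Step 3: the contradiction.} By Theorem \ref{thm:pos}, fix $T$ with $\int\alpha_T\,\dd\mu\ge1$. By (ii),
\[
\int\cA\,\dd\pi_k=\int\E_{v_0}\Big[\frac1T\int_0^T\cA(\sP v_t,y_t)\,\dd t\Big]\pi_k(\dd v_0)+o(1).
\]
The integrand is uniformly integrable by \eqref{eq:Psi} and (iv). By Lemma \ref{lem:ops}, $\cA$ is uniformly continuous in $(q,y/\|y\|)$ on each set $\{\Theta(q)\le\rho\}$. So \eqref{eq:window} shows that the right side is at least $\int\alpha_T(\sP v_0)\,\pi_k(\dd v_0)-o(1)$. This converges to $\int\alpha_T\,\dd\mu\ge1$, contradicting \eqref{eq:neg}.\qed

\subsection{Proof of Corollary \ref{cor:main}}

The time averages started from $0$ give an invariant measure carried by $\cS_d$. Let $p$ be a prime dividing $d$, and start instead from $\cos(dx/p)$. The subspace $\cS_{d/p}$ is closed and invariant. So Theorem \ref{thm:main} gives an invariant measure carried by $\cS_{d/p}\setminus\cS_d$. Almost every ergodic component of each of these measures is carried by the same set. For distinct primes $p,p'$ we have $\cS_{d/p}\cap\cS_{d/p'}=\cS_d$, so the sets are disjoint.\qed

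\end{document}
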